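\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\UU}{\mathbb U}
\newcommand{\kk}{\mathbf k}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\title[Rational maps and the ratio of volumes]{Estimates for the number of rational maps between varieties of general type in terms of the ratio of their volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of dominant rational maps $X\dashrightarrow Y$ between complex projective varieties of general type is at most
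$\{A\cdot\vol X\}^{B\cdot\vol X/\vol Y}$, where $A,B$ depend only on $n=\dim X$. For $n$-dimensional manifolds with ample canonical bundles this replaces the exponent $\{B\cdot K_X^n\}^2$ of Bandman and Dethloff by $B\cdot K_X^n/K_Y^n$. In particular the number of maps is polynomial in $\vol X$ when the ratio of the volumes is bounded. We show that the last statement remains true when $Y$ varies among the $n$-dimensional varieties of general type.
\end{abstract}
\maketitle

\section{Introduction}

For complex projective varieties $X,Y$ of positive dimension we write $R(X,Y)$ for the set of dominant rational maps $X\dashrightarrow Y$. A \emph{target} of $X$ is such a map with $Y$ of general type, taken up to birational transformations of $Y$. The volume $\vol X$ is the volume of the canonical class of a desingularization. It equals $K_X^n$ for an $n$-dimensional manifold with $K_X$ nef. The theorems of de Franchis and Severi have the following form in arbitrary dimension.

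\begin{theorem}\
\begin{enumerate}
\item[a)] \textup{(\cite{KO})} If $Y$ is of general type, then $R(X,Y)$ is finite.
\item[b)] \textup{(\cite{Mae}, with \cite{HM}, \cite{Tak}, \cite{Tsu})} Every $X$ has finitely many targets.
\end{enumerate}
\end{theorem}

For manifolds with ample canonical bundles, Bandman and Dethloff \cite[Theorem 1.6]{BD} obtained an estimate of the form
$$\#R(X,Y)\le\{A\cdot K_X^n\}^{\{B\cdot K_X^n\}^2},$$
and Heier \cite{Hei} made the constants explicit. Naranjo and Pirola \cite{NP} proved the bound $2n(K_X^n)^2(2K_X^n/K_Y^n+1)^{b_n(X)b_n(Y)}$ when the canonical bundles are nef and big and the canonical image of $Y$ has dimension at least $n-1$. They have sharper results for $n\le3$. For a curve $X$ of genus $g$, Tanabe \cite{Tan1} proved a bound $(cg)^{2g}$, and Chamizo and Fuertes \cite{CF} bounded the number of maps of degree at most $d$ by $8(g-1)(2d)^{2g}$.

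In all these estimates the exponent grows with $X$, even for $X=Y$. Yet the order of the birational automorphism group is bounded by a polynomial in the volume (Szab\'o \cite{Sza}), and in fact by a linear function (Hacon, McKernan and Xu \cite{HMX}). Those proofs depend on the group structure. Heier \cite{Hei} proposed:

\begin{conjecture}\label{heier}
For curves $X,Y$ of genus at least $2$, the number $\#R(X,Y)$ is bounded by a polynomial in the genus of $X$.
\end{conjecture}

Our main result is the following.

\begin{theorem}\label{A}
There are constants $A,B$, depending only on $n$, such that for all varieties $X,Y$ of general type with $\dim X=n$
$$\#R(X,Y)\le\{A\cdot\vol X\}^{B\cdot\vol X/\vol Y}.$$
\end{theorem}

Nothing is assumed about singularities, indices, canonical maps or the dimension of $Y$. The bound is polynomial when $\vol X/\vol Y$ is bounded, and subexponential as soon as $\vol Y$ grows faster than $\log\vol X$. For curves the method gives Conjecture \ref{heier} for maps of bounded degree (Corollary \ref{curves}). We do not prove the full conjecture: for fixed $Y$ our exponent is still linear in $\vol X$.

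For the number of targets no polynomial bound exists (Kani \cite{Kan}). Upper bounds are found in \cite{Hei}, with exponent of order $(K_X^n)^{n+5}$, in \cite{GP}, and for curves in \cite{Tan2}. Here too the growth becomes polynomial once the ratio of the volumes is bounded.

\begin{theorem}\label{B}
Let $X$ be of general type and dimension $n$, and let $\rho\ge1$. The number of targets $X\dashrightarrow Y$ with $\dim Y=n$ and $\vol Y\ge\vol X/\rho$ is at most
$$\{A\cdot\vol X\}^{B\rho^{n+1}\log(2\rho)},$$
where $A,B$ depend only on $n$.
\end{theorem}

Both theorems are deduced in section 6 from an estimate for correspondences which respect pluricanonical forms (Theorem \ref{C}). The projective models needed for this are constructed in section 1. As in \cite{BD}, the proof ends with rigidity and B\'ezout's theorem. The gain comes from applying them in a space with only about $\vol X/\vol Y$ coordinates.

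We obtain these coordinates as follows. Interpolation with high multiplicity at a few points of the graph of a map confines the graph to a subvariety of $X\times Y$ with small fibres over $X$ (section 4). These fibres lie in the members of a covering family of $Y$ which does not depend on the map, and we repeat the interpolation on a general member. An infinitesimal rigidity statement (section 2) then shows that the map on this member determines its transversal derivatives through \emph{linear} equations. Section 3 controls the degrees of the resulting formulas.

Several ideas are borrowed. The interpolation is modelled on the list decoding algorithm of Guruswami and Sudan \cite{GS}, and its dimension counts on Ruzsa's covering argument in additive combinatorics. Lemma \ref{short} uses the differentiation and gap arguments of \cite{Fal} and \cite{EKL}; compare the fibrations of \cite{HK}. Proposition \ref{rigid} uses Bogomolov's device of extracting a root of a pluriform in order to obtain a closed form.

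We use the following notation and conventions.
\begin{itemize}
\item $C$ -- a positive constant depending only on $n$, not always the same.
\item $\delta\ge2$ -- a size parameter. A number is \emph{moderate} if it is at most $\delta^C$.
\item $\UU$ -- an algebraically closed field of infinite transcendence degree over $\CC$. Points have coordinates in $\UU$.
\item $\kk,\kk',\dots$ -- algebraically closed fields between $\CC$ and $\UU$, of finite transcendence degree over $\CC$.
\item $\loc(z/\kk)$ -- the affine variety over $\kk$ with generic point $z$. Varieties are irreducible, and degrees are those of projective closures.
\item $Q^D$ -- the result of applying a derivation $D$ to the coefficients of $Q$.
\end{itemize}
By B\'ezout's theorem we mean two facts. The components of the zero set on a variety $S$ of polynomials of degree at most $e$ have total degree at most $e^{\dim S}\deg S$ (\cite[\S1, Sublemma]{BD}). A polynomial of degree $e$ which is not zero on $S$ has order at most $e\deg S$ at each smooth point.

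\section{Pluricanonical models of large degree}

By \cite{HM}, \cite{Tak}, \cite{Tsu} there is an $r_0=r_0(n)$ such that $|rK_Y|$ is birational for all $r\ge r_0$ and all smooth $Y$ of general type and dimension at most $n$. Let $\dim Y=n$ and let $d_r$ be the degree of the image. Then
$$1\le d_r\le r^n\vol Y,\qquad h^0(rK_Y)\le d_r+n.$$
In particular $\vol Y\ge r_0^{-n}$. We need an inequality in the opposite direction. It is trivial when $r_0K_Y$ is very ample.

\begin{proposition}\label{model}
There is an $r$ with $r_0\le r\le(C\vol Y)^C$ and $d_r\ge r^n\vol Y/C$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{model}]
Put $\varepsilon_r=r^n\vol Y/d_r$ for $r\ge r_0$. By Fujita approximation \cite[11.4.4]{Laz} we may choose a smooth model on which the mobile part $H$ of $|rK|$ is free and $rK\sim_{\mathbb Q}N+E$. Here $N$ is nef with $N^n\ge r^n\vol Y/2$, and $E$ is effective with simple normal crossing support. Put $M=rK-\lfloor E\rfloor$, and let $T$ be the curve cut out by $n-1$ general members of $|H|$. Kawamata--Viehweg vanishing on the successive intersections shows that
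$$H^0(K+M+nH)\longrightarrow H^0(T,K_T+M+H)$$
is onto. For $r'=(n+1)r+1$, Riemann--Roch on $T$ and the Khovanskii--Teissier inequality give
$$(n+1)d_{r'}\ge h^0(r'K)\ge N\cdot H^{n-1}\ge (N^n)^{1/n}d_r^{1-1/n}.$$
So $\varepsilon_{r'}\le C_1\varepsilon_r^{1-1/n}$ with $C_1=2(n+1)(n+2)^n$. As long as $\varepsilon_r>(2C_1)^n$, the passage from $r$ to $r'$ at least halves $\varepsilon_r$. Starting from $r_0$, we stop after at most $\log_2(r_0^n\vol Y)$ steps.
\end{proof}

\section{Rigidity of canonical correspondences}

In this section and in section 5, $X$ and $Y$ are hypersurfaces in $\mathbb A^{n+1}$, defined over $\CC$, of degree at most $\delta$. On each of them the first $n$ coordinates are algebraically independent. A pluricanonical form is \emph{regular} if it is regular on a smooth projective model.

\begin{definition}
An $n$-dimensional variety $\Gamma\subset X\times Y$ over $\kk$ which dominates both factors is an \emph{$r$-canonical correspondence} if the following holds. There are regular $r$-canonical forms $s_0,\dots,s_n$ on $X$ and $s_0',\dots,s_n'$ on $Y$, defined over $\kk$, such that $s_i$ and $s_i'$ have the same pull-back to $\Gamma$, and $s_1/s_0,\dots,s_n/s_0$ are algebraically independent.
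\end{definition}

The graph of a dominant rational map to a variety of general type is an example, for $r\ge r_0$. The aim of the section is Proposition \ref{rigid}. Its formulation needs a lemma, which serves as a substitute for a desingularization of moderate degree.

\begin{lemma}\label{frame}
There is a polynomial $P\in\CC[x_1,\dots,x_n,U]$ of moderate degree with the following properties.
\begin{enumerate}
\item[1)] Its roots in $\overline{\CC(X)}$ are simple and nonzero. They form a set $\cU=\cU_1\cup\dots\cup\cU_n$, where each element of $\cU_i$ is $x_i-\theta$ with $\theta$ algebraic over $\CC(x_1,\dots,x_{i-1})$.
\item[2)] If $a\,(dx_1\wedge\dots\wedge dx_n)^r$ is regular on $X$, then every valuation $\nu$ of $\CC(X)(\cU)$ over $\CC$ satisfies
\begin{equation}\label{val}
\nu(a)+r\sum_{i=1}^n\max_{u\in\cU_i}\nu(u)\ge0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{frame}]
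Let $F_{n+1}$ be the equation of $X$. For $i=n,\dots,1$ let $F_i(x_1,\dots,x_i)$ be the squarefree part of $x_i\operatorname{Res}_{x_{i+1}}(F_{i+1},\partial F_{i+1}/\partial x_{i+1})$. Let $\cU_i$ be the set of roots of $F_i(x_1,\dots,x_{i-1},x_i-U)$, and let $P$ be the squarefree part of the product of these $n$ polynomials. This gives 1).

Put $O_i=\{F_1\cdots F_i\ne0\}\subset\CC^i$. For $z\in O_i$ and $j\le i$ let $\varrho_j(z)$ be the distance from $z_j$ to the nearest root of $F_j(z_1,\dots,z_{j-1},\cdot)$.

\smallskip
\emph{Claim. For every $z\in O_i$ there is an injective holomorphic map $\Phi$ from the unit polydisc to $O_i$ with $\Phi(0)=z$ and $|\det\Phi'(0)|\ge\varrho_1(z)\cdots\varrho_i(z)/C$.}
\smallskip

Landau's theorem \cite{Hem} says that $|g'(0)|\le2|g(0)|(|\log|g(0)||+C)$ for a holomorphic function $g$ on the unit disc which omits $0$ and $1$. Integrating along radii we get, also on a polydisc,
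\begin{equation}\label{landau}
|\log g(\zeta)-\log g(0)|\le C|\zeta|\,\bigl(1+\bigl|\log|g(0)|\bigr|\bigr)\qquad(|\zeta|\le1/2).
\end{equation}

Suppose that $\Phi$ has been found for $(z_1,\dots,z_{i-1})$. Along $\Phi$ the roots $\theta_0,\theta_1,\dots$ of $F_i$ are holomorphic and everywhere distinct. Let $\theta_0(0)$ be nearest to $z_i$. Put $h_0=z_i-\theta_0(0)$ and $d_l=\theta_l-\theta_0$ for $l\ge1$. If there is no $d_l$, put $h=h_0$. Otherwise put
$$h=h_0\,(d_j/d_j(0))^{1-\tau}(d_k/d_k(0))^{\tau},$$
with $j,k$ and $\tau\in[0,1]$ chosen as follows. If $|h_0|$ lies between two of the numbers $|d_l(0)|$, take consecutive ones with $|h_0|=|d_j(0)|^{1-\tau}|d_k(0)|^\tau$. If not, take $j=k$ with $|d_j(0)|$ nearest to $|h_0|$. In both cases, at the origin and for every $l$,
$$(1-\tau)\bigl|\log|d_j/d_l|\bigr|+\tau\bigl|\log|d_k/d_l|\bigr|\le\bigl|\log|h/d_l|\bigr|.$$
Each $d_j/d_l$ either omits $0$ and $1$ or is constant. Therefore \eqref{landau} holds for $g=d_l/h$.

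By the choice of $\theta_0$ we have $|1-g(0)|\ge1$. Treating the cases $|\log|g(0)||\le2$ and $|\log|g(0)||>2$ separately, we obtain $|1-g(\zeta)|\ge1/2$ for $|\zeta|\le\epsilon$, where $\epsilon>0$ is a constant. So the map
$$(\zeta,\zeta_i)\longmapsto\bigl(\Phi(\epsilon\zeta),\ \theta_0(\epsilon\zeta)+h(\epsilon\zeta)(1+\zeta_i/2)\bigr)$$
avoids all roots of $F_i$. This proves the Claim.

Over $O_n$ the variety $X$ is an unramified covering, so the polydiscs lift injectively to $X$. The integral of $|a|^{2/r}|dx_1\wedge\dots\wedge dx_n|^2$ over $X$ is finite. By the mean value inequality, $|a|(\varrho_1\cdots\varrho_n)^r$ is bounded over $O_n$. Take a projective model of $\CC(X)(\cU)$ on which all functions $a(u_1\cdots u_n)^r$, $u_i\in\cU_i$, are morphisms to $\mathbb P^1$. The minimum of their absolute values is bounded on a dense set, hence everywhere. So one of them is regular at the centre of $\nu$.
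\end{proof}

Let $P',\cU'$ be the corresponding objects for $Y$. Let $(x,y)$ be a generic point of an $r$-canonical correspondence over $\kk_0$, and let $\kk\supset\kk_0$ be arbitrary. Put $L=\overline{\kk(x)}=\overline{\kk(y)}$, and assume that $L/\kk$ has a transcendence basis $t_1,\dots,t_q$ with $q\ge1$. We regard the roots of $P(x,U)$ and $P'(y,U)$ as elements of $L$, indexed by the disjoint union $\cU\sqcup\cU'$.

Let $\xi=(\xi_u)$ be a family of elements of $L$ with the same index set. For a tuple $\mathbf u=(u_0,\dots,u_q)$ in $\cU\sqcup\cU'$ put
$$J_i=\det\Bigl(\frac{\partial\log u_j}{\partial t_k}\Bigr)_{j\ne i,\ 1\le k\le q},\qquad g_{\mathbf u}(\xi)=\sum_{i=0}^q(-1)^i\xi_{u_i}J_i.$$
We call $\xi$ \emph{admissible} if for every $\mathbf u$ with $J_0\ne0$
\begin{equation}\label{test}
g_{\mathbf u}(\xi)/J_0\ \text{ is integral over }\ \kk[J_1/J_0,\dots,J_q/J_0].
\end{equation}
Each condition \eqref{test} is $\kk$-linear in $\xi$.

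\begin{proposition}\label{rigid}\
\begin{enumerate}
\item[1)] If $D$ is a derivation of $L$ with $D\kk\subset\kk$, then $(Du/u)$ is admissible.
\item[2)] Let $\eta$ be a $\kk$-derivation of $L$. If the family which equals $\eta u/u$ on $\cU$ and $0$ on $\cU'$ is admissible, then $\eta=0$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{rigid}]
We work in a finite extension $M$ of $\kk(t)$ which contains all elements in question. Let $\nu$ run over the prime divisors on smooth projective models of $M/\kk$. Choose \'etale coordinates at the generic point of $\nu$, the first of which is an equation of $\nu$. For a derivation $D$ of $\kk$ let $D_\nu$ be the extension to $M$ which kills these coordinates. It preserves $\mathcal O_\nu$, and so $D_\nu u/u\in\mathcal O_\nu$ for all $u\in M^*$.

1) The difference $D-D_\nu$ is a combination of the $\partial/\partial t_k$. Hence the determinant $g_{\mathbf u}$ has the same value for $D$ and $D_\nu$, and $\nu(g_{\mathbf u})\ge\min_i\nu(J_i)$. Thus $g_{\mathbf u}/J_0$ is regular at every $\nu$ at which all $J_i/J_0$ are regular. This implies \eqref{test}.

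2) Let $\omega_i$ be an $r$-th root of $s_i=s_i'$, viewed as an $n$-form of $M/\kk_0$. Contract it with extensions of $n-q$ derivations of $\kk/\kk_0$, and restrict the result to $\kk$-derivations. This gives a $q$-form $\bar\omega_i$ of $M/\kk$. It does not depend on the extensions, because any $q+1$ derivations of $M/\kk$ are linearly dependent. As $x_1,\dots,x_n$ are algebraically independent over $\kk_0$, we can choose the $n-q$ derivations so that $\bar\omega_0\ne0$. Then $(\bar\omega_i/\bar\omega_0)^r=s_i/s_0$.

Fix $\nu$. Inequality \eqref{val} persists for $\kk_0$-linear combinations of regular forms. It says that $\omega_i$ is an $\mathcal O_\nu$-multiple of $d\log u_1\wedge\dots\wedge d\log u_n$ for suitable $u_j\in\cU_j$. Using the extensions $D_\nu$, we see that $\bar\omega_i$ is an $\mathcal O_\nu$-combination of exterior products of forms $d\log u$ with $u\in\cU$. The same holds with $\cU'$ in place of $\cU$.

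Let $\xi$ be the given family. Choose $u_1,\dots,u_q\in\cU\sqcup\cU'$ whose logarithmic Jacobian has the least valuation. Let $\zeta$ be the $\kk$-derivation with $\zeta u_j/u_j=\xi_{u_j}$ for $j=1,\dots,q$. For any $u_0$ we have $g_{\mathbf u}(\xi)/J_0=\xi_{u_0}-\zeta u_0/u_0$, and this lies in $\mathcal O_\nu$ by \eqref{test}. So $(\eta-\zeta)u/u\in\mathcal O_\nu$ on $\cU$, and $\zeta u/u\in\mathcal O_\nu$ on $\cU'$. It follows that the contraction
$$\iota_\eta\bar\omega_i=\iota_{\eta-\zeta}\bar\omega_i+\iota_\zeta\bar\omega_i$$
has at most a logarithmic pole along $\nu$.

Take a model on which the poles of $\iota_\eta\bar\omega_i$ lie in a normal crossing divisor. There it is a global logarithmic form, hence closed \cite[3.2.14]{Del}. For a function $\phi$ we have $d\iota_\eta(\phi\bar\omega_0)=\eta(\phi)\bar\omega_0+\phi\,d\iota_\eta\bar\omega_0$. Therefore $\eta(s_i/s_0)=0$ for all $i$. Since $L$ is algebraic over $\kk(s_1/s_0,\dots,s_n/s_0)$, we get $\eta=0$.
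\end{proof}

\begin{corollary}\label{overC}
An $r$-canonical correspondence over any $\kk$ is, as a subvariety, defined over $\CC$.
\end{corollary}

\begin{proof}
Let $(x,y)$ be a generic point over $\kk=\kk_0$. Extend a derivation $D$ of $\kk/\CC$ to $L$ by $Dy=0$, and let $\eta$ be the $\kk$-derivation with $\eta x=Dx$. The two parts of Proposition \ref{rigid} give $Dx=0$. Hence $x$ is algebraic over $\CC(y)$, and $\loc((x,y)/\CC)$ has dimension $n$.
\end{proof}

\section{Formulas of moderate degree}

Let $\Sigma$ be a finite set. A \emph{quantity} is a map $\Sigma\to\UU$. Points, polynomials and subspaces may depend on the element of $\Sigma$ in the same way. Fix a tuple $p$ of moderately many quantities. A finite family of quantities $z_i$ is \emph{computable} if
$$z_i=\Psi_i(p)/\Psi_0(p)\quad\text{on }\Sigma,$$
where the $\Psi_i$ are polynomials over $\UU$ of moderate degree, the same for all elements of $\Sigma$, and $\Psi_0(p)$ is nowhere zero. A subspace is computable if it has a computable basis.

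A \emph{thinning} replaces $\Sigma$ by a subset with at least $\delta^{-C}\#\Sigma$ elements. One thinning makes any integer of moderate size constant. In the statements below the constants in the conclusion depend only on $n$ and on the constants in the hypothesis. We shall nest these statements only a bounded number of times.

\smallskip
a) \emph{After a thinning, the kernel of a computable matrix with moderately many columns is computable.} Indeed, make the rank constant. Since $\Sigma$ is finite, multiplication on both sides by general rational matrices makes one and the same minor of that size nonzero on all of $\Sigma$. Cramer's rule gives an echelon basis, which is defined over every field of definition of the kernel. Intersections and images of subspaces, unique solutions of linear systems and greatest common divisors in one variable reduce to this.

\smallskip
Now let $L=\overline{\kk(t_1,\dots,t_q)}$, where $q\le n$, the $t_i$ are algebraically independent over $\kk$, and $\kk,t$ are constant on $\Sigma$. For the rest of the section we assume:
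\begin{equation}\label{hyp}
\text{each $\partial/\partial t_i$ extends to a derivation $\partial_i$ of $\UU$ with $\partial_ip$ computable.}
\end{equation}
Let $\vartheta_1,\vartheta_2,\dots$ be at most $n$ commuting derivations of $L$, each a combination of the $\partial_i$ with computable coefficients. Let $L_0\subset L$ be their field of constants.

\smallskip
b) \emph{If $z\in L$ is computable, so are all $\vartheta^az$ with $|a|$ moderate.} By the chain rule the degree of the formula grows linearly with $|a|$.

\smallskip
c) \emph{Let $\phi_1,\dots,\phi_b$ be computable vectors with entries in $L$, with $b$ moderate. After a thinning, the space of $L_0$-linear relations among them is computable.} Indeed, the kernels of the matrices $(\vartheta^a\phi_j)_{|a|\le l}$ decrease with $l$, so two consecutive ones agree for some $l\le b$. That kernel is stable under the $\vartheta_i$, hence defined over $L_0$, and a) applies. In particular minimal polynomials of moderate degree are computable after a thinning.

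\smallskip
The next lemma shows that the conditions \eqref{test} are computable too.

\begin{lemma}\label{integral}
Let $z$ be a computable point with at most $C$ coordinates, all in $L$ and including $t$, such that $\loc(z/\kk)$ has moderate degree. Let $\phi_1,\dots,\phi_b,\psi_1,\dots,\psi_q$ be computable, with $b$ moderate. Suppose that for each element of $\Sigma$ they are rational functions of $z$ over $\kk$ of moderate degree. Then after a thinning the space
$$\Bigl\{c\in\kk^b:\ \sum c_i\phi_i\text{ is integral over }\kk[\psi_1,\dots,\psi_q]\Bigr\}$$
is computable.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{integral}]
Make $a=\dim\kk[\psi]$ constant. General rational combinations $w_1,\dots,w_a$ of the $\psi_i$ give a Noether normalization of $\kk[\psi]$. Complete them by general rational combinations of the $t_i$ to a transcendence basis $w_1,\dots,w_q$. Let $L_j=\overline{\kk(w_i:i\ne j)}$ be the field of constants of $\partial/\partial w_j$. Looking at the coefficients of the monic minimal polynomial of $\phi\in L$ over $\kk(w_1,\dots,w_q)$, we see that $\phi$ is integral over $\kk[\psi]$ if and only if
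\begin{enumerate}
\item[1)] $\partial\phi/\partial w_j=0$ for $j>a$, and
\item[2)] $\phi$ is integral over $L_j[w_j]$ for $j\le a$.
\end{enumerate}
By c) it suffices to express 2), for fixed $j$ and $\phi=\sum c_i\phi_i$ with $c_i\in L_j$, by computable linear equations.

Write $w=w_j$. The field $L_j(z)$ is the function field of a curve of moderate degree, so $e=[L_j(z):L_j(w)]$ is moderate. Let $\mathcal O$ be the integral closure of $L_j[w]$ in it. A general rational combination of the coordinates of $z$ is a primitive element. Multiplying it by the leading coefficient of its minimal polynomial over $L_j[w]$, we get a computable primitive element $v\in\mathcal O$.

A general rational combination $\phi^*$ of the $\phi_i$ has a pole wherever some $\phi_i$ has one. Multiply together $w$, the discriminant of $v$, and the leading coefficient of the minimal polynomial of $\phi^*$. Let $\Delta(w)$ be the squarefree part of this product. It is computable by a) and c). We have $\phi_i\in\mathcal O[1/\Delta]$, and $\Delta^\kappa\mathcal O\subset L_j[w,v]$ for a moderate $\kappa$. Put
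$$\vartheta=\frac{\Delta}{\Delta'}\frac{\partial}{\partial w},\qquad\Pi(T)=\prod_\lambda(T-\lambda),\qquad\mathcal L=(\Delta')^{2\deg\Pi}\,\Pi(\vartheta),$$
where $\lambda$ runs over the rational numbers in $[0,\kappa)$ with denominator at most $e$. The operator $\mathcal L$ has moderate order and polynomial coefficients.

At a place over $\Delta=0$, expand $\phi$ as a Puiseux series $\sum a_\lambda\Delta^\lambda$. Then $\Pi(\vartheta)\phi=\sum a_\lambda\Pi(\lambda)\Delta^\lambda$. So $\mathcal L\phi$ is divisible by $\Delta^\kappa$ there if $\phi$ is regular, and it has a pole if $\phi$ has one. At the other finite places the curve is unramified over the $w$-line, and $\mathcal L\phi$ is regular. Therefore
$$\phi\in\mathcal O\iff\mathcal L\phi\in L_j[w,v].$$
The coordinates of the $\mathcal L\phi_i$ in the basis $1,v,\dots,v^{e-1}$ have poles of moderate order at $w=\infty$. So the right-hand side says that $\sum c_i\mathcal L\phi_i$ lies in the $L_j$-span of a fixed moderate set of monomials in $w,v$. Now b), c) and a) give the required equations.
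\end{proof}

\section{Interpolation at generic points of a correspondence}

In this section $\gamma=(x,y)\in\mathbb A^{n+1}\times\mathbb A^{n+1}$ is any point with $\overline{\kk(x)}=\overline{\kk(y)}$. We write $X,Y,\Gamma$ for the loci of $x,y,\gamma$ over $\kk$, and assume that their common dimension $q$ satisfies $1\le q\le n$. Let $\alpha,\beta\ge1$ be such that
\begin{equation}\label{ratio}
\deg\Gamma\le\alpha\deg X,\qquad\deg\Gamma\le\beta\deg Y.
\end{equation}

We collect two facts. For a variety $S$ in $\mathbb A^{n+1}$ or $\mathbb A^{2n+2}$, let $h_S(e)$ be the dimension of the space of restrictions to $S$ of polynomials of degree at most $e$.

\smallskip
a) If $\dim S=k$ and $e\ge1$, then $h_S(e)\le e^k\deg S+k$, by the bound for the span of the Veronese image. If $e\ge2\deg S$, then $h_S(e)\ge e^k\deg S/C$, by projection onto a hypersurface. For all $e$ we have $h_S(3e)\le3^{2n+2}h_S(e)$. To see this, divide the exponents of the standard monomials for a graded order by $3$ with remainder.

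\smallskip
b) Let $I_1,\dots,I_l$ be primary ideals of the coordinate ring of $S$, and let $I_i$ impose $c_i$ conditions on polynomials of degree at most $e$. Suppose there are polynomials $a_i\in I_1\cap\dots\cap I_{i-1}$ of degree at most $e'$ with $a_i\notin\sqrt{I_i}$. Then $h_S(e+e')\ge\sum c_i$. Indeed, multiply each $a_i$ by $c_i$ polynomials which are independent modulo $I_i$. All the products are linearly independent.

\begin{lemma}\label{down}
For any $\kk'\supset\kk$, the loci $X',Y',\Gamma'$ over $\kk'$ satisfy \eqref{ratio} with $2^n\alpha$ and $2^n\beta$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{down}]
Take independent conjugates $(\Gamma_i',Y_i')$ of $(\Gamma',Y')$ over $\kk$. If $(i-1)h_{Y'}(e)<h_Y(e)$, some polynomial of degree at most $e$ vanishes on $Y_1',\dots,Y_{i-1}'$ but not on $Y$. If we choose it over their field of definition, it does not vanish on $Y_i'$. By b), $h_\Gamma(2e)\ge h_{\Gamma'}(e)h_Y(e)/h_{Y'}(e)$. Let $e\to\infty$. The same argument applies to $X$.
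\end{proof}

Fix an integer $e\ge\max(n+1,2\deg\Gamma)$. Let $\lambda$ be the largest order at a generic point of $Y$ of a polynomial of degree at most $e$, with coefficients in $\UU$, which is not zero on $Y$. Then $e\le\lambda\le e\deg Y$. Put
$$\mu=\lfloor\lambda/(n+1)\rfloor\ge1.$$
A subvariety $S\subset Y$ through $y$, defined over $\UU$, is \emph{short} if every polynomial of degree at most $e$ with order at least $\mu$ on $Y$ at $y$ vanishes on $S$.

Orders will be computed as follows. Suppose that a variety is defined near a point by $G_1,\dots,G_k$ with independent differentials. The maximal minors of the Jacobian matrix of $(G_1,\dots,G_k,\,\cdot\,)$ are polynomial vector fields which span the tangent space there. We call them \emph{Jacobian fields}. A function has order at least $l$ at the point if and only if all its derivatives of order less than $l$ along these fields vanish there.

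\begin{lemma}\label{short}
There is a field $\kk'\supset\kk$, of transcendence degree at most $n$ over $\kk$ and depending only on $\kk,y,e$, such that $Y'=\loc(y/\kk')$ has dimension less than $q$, has degree at most $e^C$, and contains every short subvariety.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{short}]
Let $z$ be a generic point of $Y$ over $\kk$, let $t_1,\dots,t_q$ be coordinates which are independent on $Y$, and put $\partial_i=\partial/\partial t_i$. For a polynomial $s$ and a $\kk$-derivation $D$ of $\UU$,
$$D\bigl((\partial^as)(z)\bigr)=(\partial^as^D)(z)+\sum_iD(t_i(z))\,(\partial_i\partial^as)(z).$$
Hence $\ord_zs^D\ge\ord_zs-1$. If $0<\ord_zs<\infty$, equality holds for some $D$.

Let $S$ be short and let $y'$ be a generic point of $S$. It is generic on $Y$ over $\kk$, because $y\in S$. Let $s$ have degree at most $e$ and be nonzero on $Y$. Applying $\ord_{y'}s$ suitable derivations, we obtain a polynomial which does not vanish at $y'$. Its order at $y$ is then less than $\mu$. Consequently
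\begin{equation}\label{ekl}
\ord_{y'}s\ge\ord_ys-\mu.
\end{equation}

Now take a generic point $y_0$ of $Y$, put $\kk'=\overline{\kk(y_0)}$, and choose such an $s$ over $\kk'$ with order $\lambda$ at $y_0$. Choose equations over $\kk$ of degree at most $\deg Y$ which define $Y$ transversally on a dense open set $Y^\circ$. For $0\le i\le q$ the sets
$$T_i=\{z\in Y^\circ:\ \ord_zs\ge\lambda-i\mu\}$$
are proper closed subsets of $Y^\circ$. By B\'ezout's theorem their components have degree at most $e^C$. Choose components $W_i$ of $T_i$ with $y_0\in W_0\subset\dots\subset W_q$. For dimension reasons $W_i=W_{i+1}$ for some $i$.

A generic point of $W_i$ over $\kk'$ is generic on $Y$ over $\kk$. After applying an automorphism of $\UU/\kk$ to the construction, we may assume that this point is $y$. Then $Y'$ is the closure of $W_i$, and $W_i$ is the only component of $T_{i+1}$ through $y$. By \eqref{ekl} every short $S$ has $S\cap Y^\circ\subset T_{i+1}$. So $S\subset Y'$.
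\end{proof}

Let $Z\subset X\times Y$ be a variety over $\kk$ which contains $\gamma$ as a smooth point. It contains $\Gamma$, so both projections of $Z$ are smooth at $\gamma$. Denote by $S(Z)\subset Y$ the component through $y$ of the fibre of $Z$ over $x$. Its dimension is $\dim Z-q$.

\begin{proposition}\label{cut}
Suppose that $S(Z)$ is not short. Let $\gamma_1,\gamma_2,\dots$ be independent generic points of $\Gamma$ over $\kk$. There are integers $E\le C\alpha e$ and $m_0\le C\alpha^n\beta$ with the following property. The polynomials of degree at most $E$ which have order at least $\mu$ on $Z$ at $\gamma_1,\dots,\gamma_{m_0}$ all vanish on $\Gamma$, but do not all vanish on $Z$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{cut}]
For a variety $T$ let $c_T(E)$ be the number of conditions that order at least $\mu$ at a generic point of $T$ imposes on polynomials of degree at most $E$. At any smooth point the number of conditions is at most $c_T(E)$. We first show that
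\begin{equation}\label{stair}
h_Y(e)\le C\,c_Y(e).
\end{equation}
Regard the $\partial^a$, $a\in\mathbb N^q$, as $\kk(Y)$-valued functionals on polynomials of degree at most $e$, in graded lexicographic order. Let $\Delta$ be the set of $a$ for which $\partial^a$ is not a $\kk(Y)$-combination of earlier ones. Then $\Delta$ has $h_Y(e)$ elements, all with $|a|\le\lambda$, and $c_Y(e)$ of them have $|a|<\mu$. Differentiating relations shows that $\Delta$ is stable under decreasing coordinates. As $\lambda<(2n+2)\mu$, the map $a\mapsto\lfloor a/(2n+2)\rfloor$ gives \eqref{stair}.

Put $E=\ell e$, with the integer $\ell$ to be chosen. Let $m_0$ be the least number such that every polynomial of degree at most $E$ with order at least $\mu$ on $\Gamma$ at $\gamma_1,\dots,\gamma_{m_0}$ vanishes on $\Gamma$. For $i\le m_0$ some polynomial of this degree has order at least $\mu$ at $\gamma_1,\dots,\gamma_{i-1}$ and, by independence, is nonzero at $\gamma_i$. So b) gives $m_0c_\Gamma(E)\le h_\Gamma(2E)$. The projections of $\Gamma$ are generically \'etale, so $c_\Gamma(E)\ge\max(c_X(E),c_Y(e))$. With a), \eqref{ratio} and \eqref{stair} we obtain
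\begin{equation}\label{mzero}
m_0\le C\beta\ell^q,\qquad m_0\le C_2\alpha\,b,\qquad\text{where }b=\lceil h_X(E)/c_X(E)\rceil,
\end{equation}
and $C_2$ depends only on $n$.

The polynomials of degree at most $e$ with order at least $\mu$ at a point of $Y$ form a vector bundle over a neighbourhood of $y$. Since $S=S(Z)$ is not short, for a generic point $y'$ of $S$ too there is such a polynomial at $y'$ which is not zero on $S$.

Take independent conjugates $(x_i,S_i)$, $i\le b$, of $(x,S)$ over $\kk$. On each $S_i$ take independent generic points $y_{i1},\dots,y_{i\ell}$. The points $(x_i,y_{ij})$ are generic on $Z$ over $\kk$. There are polynomials $s_{ij}$ of degree at most $e$ which have order at least $\mu$ on $Y$ at $y_{ij}$ and are nonzero at $y_{ik}$ for $k\ne j$. By the choice of $b$ there are polynomials $a_i$ of degree at most $E$ which have order at least $\mu$ on $X$ at $x_1,\dots,x_{i-1}$ and are nonzero at $x_i$. Apply b) to the products $a_i\prod_{k<j}s_{ik}$, in lexicographic order of $(i,j)$. This gives
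$$3^{2n+2}h_Z(E)\ge h_Z(3E)\ge b\,\ell\,c_Z(E).$$
Let $\ell$ be the least integer greater than $3^{2n+2}C_2\alpha$. Then $h_Z(E)>m_0c_Z(E)$ by \eqref{mzero}, and the Proposition follows.
\end{proof}

\section{On the number of canonical correspondences}

We return to the hypersurfaces $X,Y$ of section 2.

\begin{theorem}\label{C}
Let $1\le r,\alpha,\beta\le\delta$. The number of $r$-canonical correspondences $\Gamma\subset X\times Y$ over $\CC$ with $\deg\Gamma\le\alpha\deg X$ and $\deg\Gamma\le\beta\deg Y$ is at most $\delta^{C\alpha^n\beta}$.
\end{theorem}

The proof occupies the rest of the section. Put $m=\alpha^n\beta$ and let $\Sigma$ be any finite set of such correspondences. It suffices to prove $\#\Sigma\le\delta^{Cm}$ after $Cm$ thinnings.

Fix a generic point $y$ of $Y$ over $\CC$. On each $\Gamma\in\Sigma$ choose a point $\gamma=(x,y)$. It is generic on $\Gamma$, so $x$ determines $\Gamma$. We shall \emph{mark} $\gamma$ and at most $Cm$ further points $\iota\gamma$, where the $\iota$ are automorphisms of $\UU$ independent of $\Gamma$. To begin with, $p$ consists of the coordinates of the marked points.

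\medskip
\noindent\textbf{a) Descent to a point.}
We construct fields, independent of $\Gamma$,
$$\CC=\kk_0\subset\kk_0^+\subset\kk_1\subset\kk_1^+\subset\dots\subset\kk_l=\kk_l^+,\qquad l\le n.$$
The loci $X_j,Y_j,\Gamma_j$ of $x,y,\gamma$ will be the same over $\kk_j$ and $\kk_j^+$, and will have moderate degree. Their dimension will decrease with $j$, and $Y_l=\{y\}$. By Lemma \ref{down} they satisfy \eqref{ratio} with $C\alpha$ and $C\beta$.

At level $j$ we keep a current field $\kk$ and a variety $Z\subset X_j\times Y_j$. This variety is the component through $\gamma$ of the zero set of polynomials $G_1,\dots,G_k$ of moderate degree, whose differentials at $\gamma$ are independent. Their coefficients lie in $\kk$ and are computable. We start with $\kk=\CC$ and $Z=X\times Y$.

Suppose that $\dim Y_j>0$. Choose a moderate $e$ as in section 4, the same for all $\Gamma$. After a thinning one of the following two cases holds on all of $\Sigma$.

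\smallskip
1. \emph{$S(Z)$ is not short.} Make the numbers $E,m_0$ of Proposition \ref{cut} constant. Choose automorphisms $\iota_1,\dots,\iota_{m_0}$ of $\UU/\kk$ such that $y,\iota_1y,\dots,\iota_{m_0}y$ are independent over $\kk$. Mark the points $\iota_i\gamma$ and replace $\kk$ by $\overline{\kk(\iota_1y,\dots,\iota_{m_0}y)}$. The new marked points are rational over this field, and the loci do not change.

By means of the Jacobian fields and 3\,a), the space of polynomials in Proposition \ref{cut} is computable. A general rational combination $G$ of its basis has coefficients in $\kk$, and vanishes at $\gamma$ but not on $Z$. Its order $\kappa$ on $Z$ at $\gamma$ is moderate, and we make it constant. For a general rational combination $\theta$ of the Jacobian fields, $\theta^\kappa G(\gamma)\ne0$. Add the equation $G_{k+1}=\theta^{\kappa-1}G$. This gives a new $Z$ of the required kind, whose dimension is smaller by one.

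\smallskip
2. \emph{$S(Z)$ is short.} Put $\kk_j^+=\kk$ and $Z_j=Z$, and let $\kk_{j+1}$ be the field of Lemma \ref{short}. Add to the $G_i$ equations over $\kk_{j+1}$ of degree at most $\deg Y_{j+1}$ which define $Y_{j+1}$ in $Y_j$ transversally at $y$. They do not depend on $\Gamma$. The differentials remain independent, because $Z_j\to Y_j$ is smooth at $\gamma$. We get a variety $Z'$ of dimension $\dim Y_{j+1}+\dim S(Z_j)$.

Let $y'$ be a generic point of $S(Z_j)$ over $\overline{\kk_{j+1}(x)}$. Since $S(Z_j)\subset Y_{j+1}$, the locus of $(x,y')$ over $\kk_{j+1}$ lies in $Z_j\cap(X_{j+1}\times Y_{j+1})$. It contains $\gamma$ and has the same dimension as $Z'$, so it equals $Z'$. Thus $Z'\subset X_{j+1}\times Y_{j+1}$, and we enter level $j+1$ with $\kk_{j+1}$ and $Z'$. As the added equations involve only the second factor, we also have
\begin{equation}\label{tangent}
(\xi,0)\in T_\gamma Z_j\ \Longrightarrow\ \xi\in T_xX_{j+1}.
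\end{equation}

\smallskip
The first case lowers $\dim S(Z)$. The second preserves it and lowers $\dim Y_j$. So each case occurs at most $n$ times.

\medskip
\noindent\textbf{b) Ascent by differentiation.}
Call $p$ \emph{closed over $\kk$} if $Dp$ is computable for every $\kk$-derivation $D$ of $\UU$. We now allow $p$ to be enlarged by quantities $u$ which are roots of $P(x,U)$ or of $P'(y,U)$. For a root of $P$,
\begin{equation}\label{du}
\frac{Du}{u}=-\frac{\sum_{i\le n}P_{x_i}(x,u)\,Dx_i}{u\,P_U(x,u)},
\end{equation}
and similarly for $P'$. So closedness is a condition on the marked points only, and it survives such enlargements.

\smallskip
\emph{Claim. For each $j$, after $Cm$ thinnings and the addition of $Cm$ roots, $p$ is closed over $\kk_j^+$.}
\smallskip

For $j=l$ all marked points are rational over $\kk_l$, so $Dp=0$. Assume the Claim for $j+1$. Put $\kk=\kk_{j+1}$ and $L=\overline{\kk(y)}$. Choose a transcendence basis $t_1,\dots,t_q$ of $L/\kk$ among the coordinates of $y$. It remains independent over $\kk_{j+1}^+$, so \eqref{hyp} holds.

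Let $z_1,\dots,z_{2n+2}$ be the coordinates of $\gamma$, and let $Q_i$ be the irreducible polynomial over $\kk$ with $Q_i(t,z_i)=0$. After a thinning its degree is constant, a fixed monomial occurs in it with coefficient $1$, and it is computable by 3\,c). Let $\cV$ be the $\kk$-space of tuples $\dot Q=(\dot Q_i)$, where $\deg\dot Q_i\le\deg Q_i$ and $\dot Q_i$ does not contain that monomial. With $Q_i'$ the derivative in the last variable, the formula
$$\xi(\dot Q)_i=-\dot Q_i(t,z_i)/Q_i'(t,z_i)$$
defines an injective linear map $\xi:\cV\to L^{2n+2}$. Substituting $\xi(\dot Q)$ for $D\gamma$ in \eqref{du} and in its analogue for $P'$, we get a family indexed by $\cU\sqcup\cU'$.

Let $\cV_{\mathbf u}\subset\cV$ be the subspace where this family satisfies \eqref{test}. For $q=0$ we do not use these subspaces. Let $\cV_0$ be the subspace where $\xi(\dot Q)\in T_\gamma Z_j$. Put $\cV^*=\cV_0\cap\bigcap_{\mathbf u}\cV_{\mathbf u}$. This space has two properties.

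\smallskip
1) \emph{If $D$ is a derivation of $\kk$ over $\kk_j^+$, then $Q^D\in\cV^*$.} Extend $D$ to $L$ by $Dt=0$. Then $\xi(Q^D)=D\gamma$. This vector is tangent to $Z_j$, which is defined over $\kk_j^+$. The conditions \eqref{test} hold by Proposition \ref{rigid}, 1).

2) \emph{If $\dot Q\in\cV^*$ and its components belonging to $y$ vanish, then $\dot Q=0$.} By \eqref{tangent}, $\xi(\dot Q)=(\eta x,0)$ for a $\kk$-derivation $\eta$ of $L$. By Proposition \ref{rigid}, 2), or trivially if $q=0$, we have $\eta=0$.

\smallskip
Write $Q=\Psi(p)$ with a rational map $\Psi$ of moderate degree. We take $\Psi$ constant in the normalized coefficients and in the components belonging to $y$, since these do not depend on $\Gamma$. Let $\mathcal T\subset\cV\otimes\UU$ be the image of the differential of $\Psi$ at $p$. Its dimension is at most the length of $p$, hence at most $Cm$. Extend a derivation $D$ as in 1) to $\UU$. The chain rule gives
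\begin{equation}\label{affine}
Q^D\in\Psi^D(p)+\mathcal T.
\end{equation}

By 2), $\mathcal T\cap(\cV^*\otimes\UU)=0$. So for each $\Gamma$ we can choose $Cm$ tuples $\mathbf u$, with repetitions if necessary, such that $\cV_0$ and these $\cV_{\mathbf u}$ already cut $\mathcal T$ down to zero. Add their entries to $p$, after one thinning for each tuple to fix which entries belong to $\cU$.

The space $\cV_0$ is computable by 3\,c). Each chosen $\cV_{\mathbf u}$ is computable after a thinning, by Lemma \ref{integral} applied to the point $(\gamma,\mathbf u)$. Each of these applications uses only the old tuple $p$ and the entries of its own $\mathbf u$, so they are not nested. By 1), $Q^D$ is the unique point of the affine space \eqref{affine} which lies in the $\UU$-spans of all the chosen subspaces. Hence $Q^D$ is computable.

We do this for a basis of the derivations of $\kk/\kk_j^+$, which has at most $n$ elements. The restriction to $\kk$ of any $\kk_j^+$-derivation $D$ of $\UU$ is a $\UU$-combination of these. So $Q^D$ is computable for all such $D$.

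A marked point is either rational over $\kk_j^+$, and then killed by $D$, or conjugate to $\gamma$ over $\kk$. In the second case its coordinates $z_i^*$ are simple roots of $Q_i(t^*,\cdot)$, where $t^*$ and $Dt^*$ do not depend on $\Gamma$. Applying $D$ to $Q_i(t^*,z_i^*)=0$ shows that $Dz_i^*$ is computable. The Claim is proved.

\medskip
\noindent\textbf{c) The count.}
Now $p$ has length at most $Cm$ and is closed over $\kk_0^+$. So section 3 applies with $\kk=\CC$ and $t=(y_1,\dots,y_n)$. After a thinning, the irreducible polynomials $Q_i$ over $\CC$ with $Q_i(t,x_i)=0$ are computable.

Let $F$ be the equation of $X$. By adjunction, a regular $r$-canonical form on $X$ is $a(x)(dx_1\wedge\dots\wedge dx_n/F_{x_{n+1}})^r$ with a polynomial $a$ of degree at most $r\delta$. The same holds on $Y$. Fix bases of the two spaces of forms. The pairs of forms with equal pull-backs to $\Gamma$ are then the $\CC$-linear relations among moderately many computable elements. By 3\,c), and by taking general rational combinations, we obtain computable pairs $(s_i,s_i')$, $0\le i\le n$, as in Definition 2.1.

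Evaluate the formulas for $x,Q_i,s_i,s_i'$ at an arbitrary point $p^*$ at which their denominators do not vanish, and denote the results by a star. Let $W$ be the set of those $p^*$ for which the following holds.
\begin{enumerate}
\item[1)] Each $x_i^*$ is a simple root of $Q_i^*(t,\cdot)$, and $F_{x_{n+1}}(x^*)\ne0$. The $Q_i^*$ then define a formal germ $\varphi:(Y,y)\to(\mathbb A^{n+1},x^*)$.
\item[2)] The form $s_0'^*$ is nonzero at $y$, and the ratios $s_i'^*/s_0'^*$ have nonzero Jacobian at $y$.
\item[3)] Up to order $\Lambda$ at $y$, we have $F\circ\varphi=0$, and $\varphi$ pulls $s_i^*$ back to $s_i'^*$.
\end{enumerate}
The graph of $\varphi$ is the germ of an $n$-dimensional variety $\Gamma^*$ of moderate degree. The identities in 3) express the vanishing of rational functions of moderate degree on it. By B\'ezout's theorem we can choose a moderate $\Lambda$ for which they must hold exactly. Then $\Gamma^*\subset X\times Y$, and $\Gamma^*$ dominates $X$ because $s_0'^*\ne0$. So $\Gamma^*$ is an $r$-canonical correspondence. By Corollary \ref{overC}, $x^*$ is algebraic over $\CC(y)$.

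Thus the coordinates of $x^*$ are regular functions on $W$ with values in a proper subfield of $\UU$. They are therefore constant on each irreducible component. The set $W$ is open in the zero set of polynomials of moderate degree in at most $Cm$ variables, so it has at most $\delta^{Cm}$ components. It contains the value of $p$ at every $\Gamma\in\Sigma$, and there $x^*=x$ determines $\Gamma$. Hence $\#\Sigma\le\delta^{Cm}$. \qed

\section{Estimates for $R(X,Y)$ and for the number of targets}

A general projection and a general choice of affine coordinates turn a birational projective image of a variety into a hypersurface of the same degree, as in section 2. We use this without further comment.

\begin{proof}[Proof of Theorem \ref{A}]
Let $k=\dim Y$ and assume that $R(X,Y)\ne\emptyset$. Choose $r$ for $Y$ by Proposition \ref{model}. Take smooth models on which the finitely many $f\in R(X,Y)$ are morphisms, and on which the mobile parts $M_Y,M_X,H$ of $|rK_Y|,|rK_X|,|r_0K_X|$ are free. Let $X'$ be the intersection of $n-k$ general members of $|H|$. It passes through a general point with a general tangent space. So the maps $f|_{X'}$ are distinct and dominant, and $|M_X|$ is birational on $X'$.

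Let $d_X=M_X^kH^{n-k}$ and $d_Y=M_Y^k$ be the degrees of the images of $X'$ and $Y$. The class $M_X/r+H/r_0$ is nef and has volume at most $2^n\vol X$. Therefore
$$d_X\le Cr^k\vol X,\qquad d_Y\ge r^k\vol Y/C.$$
Since $M_X-f^*M_Y$ is effective and all classes involved are nef, the graph of $f|_{X'}$ has degree at most
$$(M_X+f^*M_Y)^kH^{n-k}\le2^kd_X.$$
In particular $d_Y\le2^kd_X$, so $\vol Y\le C\vol X$. The graph is an $r$-canonical correspondence. Theorem \ref{C} applies in dimension $k$ with
$$\alpha=2^k,\qquad\beta=2^kd_X/d_Y\le C\vol X/\vol Y,\qquad\delta=(C\vol X)^C,$$
and gives the assertion.
\end{proof}

\begin{corollary}\label{curves}
Let $X,Y$ be smooth projective curves of genus at least $2$, and let $g$ be the genus of $X$. The number of nonconstant maps $X\to Y$ of degree at most $d$ is at most $g^{Bd}$, with an absolute constant $B$.
\end{corollary}

\begin{proof}
We may assume that $d<g$ and that $Y$ has genus at most $g$. Take plane models of $Y$ and $X$ of degrees $2g+1$ and $d(2g+1)$. Apply Theorem \ref{C} with $r=1$, $\alpha=2$, $\beta=2d$ and $\delta=d(2g+1)$.
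\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We may assume that $\rho\le r_0^n\vol X$. Choose $r$ for $X$ by Proposition \ref{model}, and replace $X$ by its $r$-canonical image. A target is a subfield $\CC(Y)\subset\CC(X)$, and its index $d$ is at most $\vol X/\vol Y\le\rho$.

For a $\CC(Y)$-embedding $\tau$ of $\CC(X)$ into its algebraic closure, let $\Gamma_\tau\subset X\times X$ be the locus of $(x,\tau x)$. Forms pulled back from $Y$ show that $\Gamma_\tau$ is $r$-canonical. It determines the subfield $\{u:\tau u=u\}$ of $\CC(X)$. The field $\CC(Y)$ is the intersection of these subfields, and hence of at most $\log_2d$ of them.

It remains to bound $\deg\Gamma_\tau$. We use Petridis' proof of the Pl\"unnecke inequality \cite{Pet}, in its linear form (cf.\ \cite{Lec}). Fix a nonzero $s\in H^0(rK_Y)$ and consider the subspaces
$$W=H^0(jrK_Y)/s^j\subset\CC(Y),\qquad V=H^0(jrK_X)/s^j\subset\CC(X).$$
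Choose $0\ne W'\subset W$ for which $\kappa=\dim VW'/\dim W'$ is least. Let $c_1,c_2,\dots$ be a basis of $\tau V$, and put $W_i=\{w\in W':c_iw\in\sum_{k<i}c_kW'\}$. The $i$-th summand raises the dimension of $\sum c_kW'$ by $\dim W'-\dim W_i$. It raises the dimension of $\sum c_kVW'$ by at most
$$\dim VW'-\dim VW_i\le\kappa(\dim W'-\dim W_i).$$
Since $\tau$ fixes $W'$, we conclude that
$$h_{\Gamma_\tau}(j)\le\dim(V\cdot\tau V)\le\kappa\dim(\tau V\cdot W')=\kappa\dim VW'\le\frac{h^0(2jrK_X)^2}{h^0(jrK_Y)}.$$
Letting $j\to\infty$ we get $\deg\Gamma_\tau\le4^n\rho\,r^n\vol X\le C\rho\deg X$. By Theorem \ref{C} with $\alpha=\beta=C\rho$, there are at most $(C\vol X)^{C\rho^{n+1}}$ possibilities for $\Gamma_\tau$. Each target is determined by at most $\log_2\rho$ of them.
\end{proof}

\begin{remark}
The exponent in Theorem \ref{B} must grow at least like $\log_2\rho$, by examples of the kind considered in \cite{Kan}. Let $X$ be the unramified $(\mathbb Z/2)^{2h}$-covering of a curve of genus $h$, so that $\vol X=2^{2h}(2h-2)$. The group has at least $2^{k(2h-k)}$ subgroups of order $2^k$. For fixed $\rho=2^k$ and $h\to\infty$ they give $(\vol X)^{k-o(1)}$ targets. Products with a fixed variety of general type give the same in every dimension.
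\end{remark}

\end{document}
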